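\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\lc}{\lesssim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Singular integrals along fractal cones]{Weak type (1,1) bound criterion for singular integrals along fractal cones and the critical dimension $1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study planar singular integrals and maximal operators whose angular part is a singular measure, carried by a set of directions of dimension $\sigma\in(0,1)$. We show that $\sigma=1/2$ is the critical dimension for weak type $(1,1)$ bounds. For almost every random Cantor measure of dimension $\sigma>1/2$, every $L^2$ bounded operator with an $L\log L$ angular density and a standard kernel factor is of weak type $(1,1)$, although its kernel lives on a null set. The criterion applies to homogeneous singular integrals and to Calder\'on commutators, and the same bound holds for the maximal operator. For every Ahlfors regular measure of dimension $\sigma<1/2$, both the average of the directional Hilbert transforms and the maximal operator fail to be of weak type $(1,1)$.
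\end{abstract}

\maketitle

\section{Introduction}

The $L^p$ theory of singular integrals, $1<p<\infty$, covers both rough kernels and kernels carried by sets of measure zero. At $p=1$ much less is understood. The lack of a general $L^1$ theory for rough operators and singular Radon transforms is discussed in \cite{Ste93} and is the starting point of \cite{DL}. In this paper we ask how singular a kernel can be while the weak type $(1,1)$ bound survives.

We first recall what is known for locally integrable kernels. Let $\Omega$ be homogeneous of degree zero on $\R^d$, $d\ge2$, and put
\[
T_\Omega f(x)=\mathrm{p.v.}\int\frac{\Omega(y)}{|y|^d}f(x-y)\,dy,\qquad
M_\Omega f(x)=\sup_{r>0}\frac1{r^d}\int_{|y|<r}|\Omega(y)f(x-y)|\,dy .
\]

\medskip\noindent\textbf{Theorem A} (\cite{Chr88}, \cite{CR88}, \cite{Hof88}, \cite{See96}). {\it If $\Omega\in L\log L(\mathbb S^{d-1})$, then $M_\Omega$ is of weak type $(1,1)$. So is $T_\Omega$ if $\Omega$ has mean zero.}
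\medskip

Ding and Lai turned this into a criterion for non-convolution operators. Call $K$ a \emph{standard kernel} if, for some $\delta\in(0,1]$,
\begin{equation}\label{e:K}
\begin{gathered}
|K(x,y)|\lc|x-y|^{-d},\\
|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\lc\frac{|x-x'|^\delta}{|x-y|^{d+\delta}}
\quad\text{if }|x-y|>2|x-x'|.
\end{gathered}
\end{equation}

\medskip\noindent\textbf{Theorem B} (\cite{DL}). {\it Let $\Omega\in L\log L(\mathbb S^{d-1})$ and let $K$ be standard. If the singular integral with kernel $\Omega(x-y)K(x,y)$ is bounded on $L^2$, then it is of weak type $(1,1)$.}
\medskip

Under the same condition on $\Omega$, maximal truncations were treated in \cite{Lai}, \cite{LX}, and oscillatory factors in \cite{CJ}. On the other hand, several very recent preprints show that the endpoint bound is fragile.

\medskip\noindent\textbf{Theorem C.} {\it {\rm(i) (\cite{CJW})} $M_\Omega$ need not be of weak type $(1,1)$ for $\Omega\in L^1$. In the plane, $\Omega\in L(\log L)^{1/2}$ is sufficient.

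{\rm(ii) (\cite{LM}, \cite{ZJ})} $T_\Omega$ need not be of weak type $(1,1)$ for odd $\Omega\in H^1(\mathbb S^{d-1})$.

{\rm(iii) (\cite{Lac})} The lacunary spherical maximal operator is not of weak type $(1,1)$.}
\medskip

For Radon transforms along curved hypersurfaces one has the $L\log\log L$ bounds of \cite{STW}. In view of Theorem C, one might expect the weak type $(1,1)$ bound to fail whenever the angular part is a continuous singular measure. We show that it can hold, and we find the dimension at which this becomes possible.

We work in the plane and describe directions by their slopes, writing $e_\theta=(1,\theta)$. A probability measure $\nu$ on $[0,1]$ is \emph{$\sigma$-regular} if $\nu(B(\theta,r))\approx r^\sigma$ for $\theta\in\supp\nu$ and $0<r\le1$. The basic examples are
\[
H_\nu f(x)=\int\mathrm{p.v.}\!\int_\R f(x-te_\theta)\frac{dt}t\,d\nu(\theta),\qquad
M_\nu f(x)=\sup_{r>0}\frac1r\iint_{|t|<r}|f(x-te_\theta)|\,dt\,d\nu(\theta).
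\]
Both are bounded on $L^p$, $1<p<\infty$, by the method of rotations \cite{CZ56}. If $\sigma<1$, their kernels are supported on a cone of dimension $1+\sigma$. More generally, for a function $\Omega$ on $[0,1]\times\{\pm1\}$ and a standard kernel $K$, consider
\begin{equation}\label{e:T}
Tf(x)=\iint\Omega(\theta,\sgn t)K(x,x-te_\theta)f(x-te_\theta)\,|t|\,dt\,d\nu(\theta).
\end{equation}
Let $M_{\Omega,\nu}$ be $M_\nu$ with the factor $|\Omega(\theta,\sgn t)|$ inserted. When $\nu$ is Lebesgue measure, \eqref{e:T} is the operator of Theorem B with its kernel restricted to a double sector.

Our positive result concerns the following \emph{random Cantor measure} of dimension $\sigma\in(1/2,1)$. Define $N_l\in\{2,4\}$ by $N_1\cdots N_l=2^{\lfloor2\sigma l\rfloor}$, and let $\Theta_0=[0,1)$. To obtain $\Theta_l$, cut each interval of $\Theta_{l-1}$ into four equal parts and keep $N_l$ of them. The choices are uniform and independent. Let $\nu$ give equal mass to the intervals of $\Theta_l$ for every $l$. Each realization is $\sigma$-regular.

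\begin{theorem}\label{t:main}
Let $1/2<\sigma<1$. For almost every random Cantor measure $\nu$ of dimension $\sigma$, the following holds for all $\Omega$ with $\Omega(\cdot,\pm1)\in L\log L(\nu)$ and all standard kernels $K$.

{\rm(i)} Let $T$ be a bounded linear operator on $L^2(\R^2)$ such that \eqref{e:T} holds for a.e.\ $x\notin\supp f$ whenever $f$ is bounded with compact support. Then
\[
\lambda\,|\{x\in\R^2:|Tf(x)|>\lambda\}|\lc\|f\|_1,\qquad\lambda>0.
\]

{\rm(ii)} $M_{\Omega,\nu}$ is of weak type $(1,1)$.
\end{theorem}

Below dimension $1/2$ the conclusion fails for every regular measure, random or not, and for the simplest operators of the class.

\begin{theorem}\label{t:neg}
Let $0<\sigma<1/2$ and let $\nu$ be any $\sigma$-regular measure. Then neither $H_\nu$ nor $M_\nu$ is of weak type $(1,1)$.
\end{theorem}

To our knowledge, Theorem \ref{t:main} is the first weak type $(1,1)$ bound for a continuous angular measure of dimension less than one. It does not follow from Theorems A--C by approximation, since the normalized indicators of $\Theta_l$ are not uniformly integrable. We do not settle the case $\sigma=1/2$, nor that of an arbitrary regular measure with $\sigma>1/2$; see Section \ref{s:prob}.

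The usual proofs remove a neighbourhood of the Calder\'on--Zygmund squares and estimate the rest in $L^1$ and $L^2$. This cannot work here, because the image of a point mass is singular at every scale. We therefore split each bad function further according to its Riesz energy, which attaches a critical scale to each piece. Related decompositions by Hausdorff content occur in \cite{STW}. Above the critical scale we use the $TT^*$ method of \cite{Fef70}, \cite{Chr88}, \cite{CR88}, together with Kaufman's projection estimate \cite{Kau} and a removal of overlapping balls in the spirit of \cite{Tao99}. Below it we show that almost all of the image lies in a small set. This is a quantitative projection theorem of Besicovitch type. Unlike the results of \cite{PS} on random sets, it has to hold for all measures of large energy at once. The concentration argument behind it is of the kind used in \cite{LP} and \cite{SS}.

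The proof of Theorem \ref{t:neg} uses a random Kakeya construction related to \cite{BK}, and Venetian blinds as in \cite{Fal}. The blinds let us reshape the projections of $f$ in one small arc of directions after another. The total damage to the other directions is small when $\sigma<1/2$.

Section \ref{s:main} reduces Theorem \ref{t:main} to three lemmas, which are proved in Sections \ref{s:light} and \ref{s:heavy}. Section \ref{s:neg} proves Theorem \ref{t:neg}. Applications and open problems follow in Sections \ref{s:app} and \ref{s:prob}.

The letters $C,c$ denote positive constants that may change from line to line, and $A\lc B$ means $A\le CB$. Constants may depend on $\nu$, $\Omega$, $K$ and $\|T\|_{2\to2}$, but never on $f$. We write $\ell(Q)$ for the side of a square, $M$ for the Hardy--Littlewood maximal operator, and
\[
\pi_\theta z=z_2-\theta z_1,\qquad U^g(y)=\int|y-y'|^{\sigma-1}g(y')\,dy',\qquad I(g)=\int U^gg .
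\]
The quadratic form $I$ is positive definite. We often use that, for $z\neq0$, the set of $\theta\in[-1,2]$ with $|\pi_\theta z|\le r$ lies in an interval of length $\lc r/|z|$.

\section{Proof of Theorem \ref{t:main}}\label{s:main}

By homogeneity and density we may take $\lambda=1$ and let $f$ be a nonnegative dyadic step function with compact support. Let $Q$ run over the finitely many maximal dyadic squares on which the average of $f$ exceeds $1$. Then $\int_Qf\le4|Q|$, $f\le1$ off $\bigcup Q$, and $E^*=\bigcup2^{13}Q$ has measure $\lc\|f\|_1$. For any dyadic square $S$, define $i(S)$ by $2^{i(S)}=2^{10}\ell(S)$.

Fix a smooth $\chi\ge0$ supported in $[1/2,2]$ with $\sum_j\chi(2^{-j}t)=1$ for $t>0$. Let $T_j^\pm$ be the integral \eqref{e:T} with the factor $\chi(\pm2^{-j}t)$ inserted, and let $T_j=T_j^++T_j^-$. The norm of $T_j$ on $L^1$ is $\lc\|\Omega\|_{L^1(\nu)}$.

\subsection{Some key estimates}
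The first lemma sorts the bad function by energy.

\begin{lemma}\label{l:dec}
Each $f1_Q$ is a finite sum of functions $f_{Q,i}\ge0$, $i\ge i(Q)$, such that
\begin{gather}
I(f_{Q,i})\le8\cdot2^{(1+\sigma)i}\|f_{Q,i}\|_1,\label{e:up}\\
U^{f_{Q,i}}\ge2^{(1+\sigma)i}\quad\text{a.e.\ on }\{f_{Q,i}>0\},\quad\text{if }i>i(Q).\label{e:low}
\end{gather}
For dyadic $S$ put $f_S=\sum_{Q\subset S}f_{Q,i(S)}$. Then, for all dyadic $P$ and $S$,
\begin{equation}\label{e:car}
\sum_{S'\subset P}\|f_{S'}\|_1\le4|P|,\qquad I(f_S)\lc\ell(S)^{1+\sigma}\|f_S\|_1 .
\end{equation}
\end{lemma}

Put $a_S=\|f_S\|_1/|S|$ and $b_S=f_S-a_S1_S$. The second lemma deals with the scales above the critical one.

\begin{lemma}\label{l:light}
Let $\nu$ be $\sigma$-regular with $1/2<\sigma<1$, and let $|\Omega|\le1$. For each $k\ge0$ there are a set $E_k$ and functions $p_S,q_S$ such that $T^+_{i(S)+k}b_S=p_S+q_S$ off $E_k$, and
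\[
|E_k|+\sum_S\|p_S\|_1+\sum_{S,S'}|\langle q_S,q_{S'}\rangle|\lc2^{-ck}\|f\|_1 .
\]
The constants do not depend on $\Omega$.
\end{lemma}

The third lemma deals with the scales below the critical one. It is the only place where randomness is used. Put
\[
Ag(x)=\int\!\!\int_{1/2}^2g(x-te_\theta)\,dt\,d\nu(\theta).
\]

\begin{lemma}\label{l:heavy}
Almost every random Cantor measure of dimension $\sigma\in(1/2,1)$ has the following property. Let $X\ge1$, and let $g\ge0$ be bounded and supported in a square of side $2^{-10}$. Suppose that $U^g\ge X$ a.e.\ on $\{g>0\}$ and that $I(g)\le8X\|g\|_1$. Then there is a set $E$ with
\[
|E|+\int_{E^c}Ag\lc X^{-c}\|g\|_1 .
\]
\end{lemma}

\subsection{Proof of the weak type bounds}
We have $f=f_0+\sum_Sb_S$, where $f_0=f1_{(\bigcup Q)^c}+\sum_Sa_S1_S$. By \eqref{e:car},
\[
\Big\|\sum_Sa_S1_S\Big\|_2^2\le2\sum_Sa_S\sum_{S'\subset S}\|f_{S'}\|_1\lc\|f\|_1,
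\]
so $\|f_0\|_2^2\lc\|f\|_1$. If $j<i(Q)$, then $T_jf_{Q,i}$ vanishes off $E^*$. Hence, off $E^*$,
\[
Tf=Tf_0-\sum_Sa_S\Big(T-\sum_{j\ge i(S)}T_j\Big)1_S
+\sum_{k\ge1}\sum_Q\sum_{i\ge i(Q)+k}T_{i-k}f_{Q,i}
+\sum_{k\ge0}\sum_ST_{i(S)+k}b_S .
\]
It suffices to show that each of the four terms exceeds $1/4$ in modulus on a set of measure $\lc\|f\|_1$.

For the first term this follows from the $L^2$ bound. The function $(T-\sum_{j\ge i(S)}T_j)1_S$ is supported in a fixed dilate of $S$, on which only boundedly many of the $T_j1_S$, $j\ge i(S)$, are nonzero. By the $L^2$ bound and the Cauchy--Schwarz inequality, its $L^1$ norm is $\lc|S|$. So the second term has $L^1$ norm $\lc\|f\|_1$.

In the $k$th summands of the last two terms, replace $\Omega$ by $\Omega_k=\Omega1_{\{|\Omega|\le2^{\eta k}\}}$, where $\eta>0$ is small. Since $\Omega\in L\log L$, the total error in $L^1$ is
\[
\lc\|f\|_1\sum_k\|\Omega-\Omega_k\|_{L^1(\nu)}\lc\|f\|_1 .
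\]
The reflection $x\mapsto-x$ exchanges the two signs of $t$, so it is enough to consider $T_j^+$.

For the third term, apply Lemma \ref{l:heavy} to $g(y)=f_{Q,i}(2^{i-k}y)$ with $X=2^{(1+\sigma)k}$. Its hypotheses are \eqref{e:up} and \eqref{e:low}. Outside a set of measure $\lc2^{-ck}\|f_{Q,i}\|_1$, the function $T^+_{i-k}f_{Q,i}$ has $L^1$ norm $\lc2^{(\eta-c)k}\|f_{Q,i}\|_1$. Both bounds sum to $O(\|f\|_1)$.

For the fourth term, apply Lemma \ref{l:light} to $2^{-\eta k}\Omega_k$ and sum in $k$. Off $\bigcup E_k$, this term is a function of $L^1$ norm $\lc\|f\|_1$ plus a function of $L^2$ norm $\lc\|f\|_1^{1/2}$. This proves (i).

For (ii), form $T_j$ with $|\Omega|$ and $K(x,y)=|x-y|^{-2}$, so that $M_{\Omega,\nu}f\lc\sup_jT_jf$. Use the same decomposition. The operator $\sup_j|T_j|$ is bounded on $L^2$ by the one-dimensional maximal theorem, and $\sup_{j<i(S)}T_j1_S\lc1_{CS}$. The third term was estimated by absolute values. For the fourth, note that
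\[
\Big\|\sup_i\Big|\sum_{i(S)=i}q_S\Big|\,\Big\|_2^2\le\sum_{S,S'}|\langle q_S,q_{S'}\rangle| .
\]
This proves Theorem \ref{t:main}, given the three lemmas. \qed

\section{Proofs of Lemmas \ref{l:dec} and \ref{l:light}}\label{s:light}

Write $g(P)=\int_Pg$. For $g,g'\ge0$ and $r\in2^\Z$ we have, with $P$ running over dyadic squares,
\begin{equation}\label{e:pair}
\iint_{|y-y'|\le r}g(y)g'(y')\,dy\,dy'\lc\sum_{\ell(P)=r}\big(g(P)^2+g'(P)^2\big).
\end{equation}
Since also $\sum_{P\ni y,y'}\ell(P)^{\sigma-1}\lc|y-y'|^{\sigma-1}$, it follows that
\begin{equation}\label{e:dy}
I(g)\approx\sum_P\ell(P)^{\sigma-1}g(P)^2 .
\end{equation}

\subsection{Proof of Lemma \ref{l:dec}}
Let $\tau_i=2^{(1+\sigma)i}$. Choose $i_0>i(Q)$ with $U^{f1_Q}\le\tau_{i_0}$, and put $r_{i_0}=f1_Q$. For $i=i_0,i_0-1,\dots,i(Q)+1$, let $f_{Q,i}$ maximize
\[
I(g)-2\tau_i\|g\|_1\quad\text{over }0\le g\le r_i,
\]
and put $r_{i-1}=r_i-f_{Q,i}$. A maximizer exists because $g\mapsto U^g$ is compact on $L^2(Q)$. Finally put $f_{Q,i(Q)}=r_{i(Q)}$.

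Comparing $f_{Q,i}$ with $(1-s1_B)f_{Q,i}$ as $s\downarrow0$, for all measurable $B$, gives \eqref{e:low}. If $0\le g\le r_{i-1}$, then
\[
I(f_{Q,i})+I(g)\le I(f_{Q,i}+g)\le I(f_{Q,i})+2\tau_i\|g\|_1 .
\]
Taking $g=f_{Q,i-1}$ gives \eqref{e:up} for $i-1$. For $i_0$ it holds by the choice of $i_0$.

The first sum in \eqref{e:car} is at most $\sum_{Q\subset P}f(Q)\le4|P|$. For the second bound use \eqref{e:dy}. The squares $P$ contained in some $Q$ contribute $\lc\sum_{Q\subset S}I(f_{Q,i(S)})$, which is acceptable by \eqref{e:up}. Any other $P$ has $f_S(P)\le\min(|P|,4|S|)$. Those of side $r$ therefore contribute $\lc r^{\sigma-1}\min(r,\ell(S))^2\|f_S\|_1$, and we sum over $r$. \qed

\subsection{Proof of Lemma \ref{l:light}}
Put $R_S=2^{i(S)+k}$ and $\eps=2^{-\delta k/4}$. Let $\phi_\eps$ be a standard nonnegative mollifier supported in $[-\eps,\eps]$. Write
\[
\omega=\Omega(\cdot,1)\nu,\qquad\mu=\omega-\omega*\phi_\eps,\qquad\tilde\nu=\nu+\nu*\phi_\eps .
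\]
Then $|\mu|\le\tilde\nu$, and $\tilde\nu(J)\lc|J|^\sigma$ for all intervals $J$. Let $p_S$ and $q_S$ be $T^+_{i(S)+k}b_S$ with $\omega$ replaced by $\omega*\phi_\eps$ and by $\mu$ respectively. The $C^1$ norm of $\omega*\phi_\eps$ is $\lc\eps^{-2}$, and $b_S$ has mean zero. By \eqref{e:K},
\[
\|p_S\|_1\lc\eps^{-2}2^{-\delta k}\|f_S\|_1=2^{-\delta k/2}\|f_S\|_1 .
\]

\emph{Step 1: the kernel of the inner product.} Let $R=R_S\ge R'=R_{S'}$. For $\theta\ne\theta'$, the substitution $y=x-te_\theta$, $y'=x-t'e_{\theta'}$ has Jacobian $|\theta-\theta'|$. As $\mu$ has no atoms,
\[
\langle q_S,q_{S'}\rangle=\iint b_S(y)b_{S'}(y')L(y,y')\,dy\,dy',\qquad
L(y,y')=\iint\psi_\theta(\theta')\,d\bar\mu(\theta')\,d\mu(\theta).
\]
Here
\[
\psi_\theta(\theta')=\frac{tt'\chi(t/R)\chi(t'/R')K(x,y)\overline{K(x,y')}}{|\theta-\theta'|},
\]
where $z=y-y'$, $t'=\pi_\theta z/(\theta'-\theta)$, $t=t'-z_1$ and $x=y+te_\theta$.

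Fix $\theta$ and put $\alpha=|\pi_\theta z|/R'$. The function $\psi_\theta$ is supported where $|\theta'-\theta|\approx\alpha$, so only $\alpha\lc1$ matters. Its numerator is $O(1/RR')$ and is $\delta$-H\"older in $t'$ at scale $R'$. Also $|\partial t'/\partial\theta'|\approx R'/\alpha$. Hence $\psi_\theta$ has size $\lc(RR'\alpha)^{-1}$ and H\"older seminorm $\lc(RR')^{-1}\alpha^{-1-\delta}$. Therefore
\[
\Big|\int\psi_\theta\,d\bar\mu\Big|\lc\frac1{RR'}\min(\alpha^{\sigma-1},\eps^\delta\alpha^{-1-\delta}).
\]
Fix $s_0\in(1/2,\sigma)$. Taking a geometric mean, we find $c_0>0$ such that
\begin{equation}\label{e:L}
|L(y,y')|\lc\frac\kappa{RR'}\int_{\alpha\lc1}\alpha^{s-1}\,d\tilde\nu(\theta)
\end{equation}
both for $(s,\kappa)=(\sigma,1)$ and for $(s,\kappa)=(s_0,\eps^{2c_0})$. In both cases $1-s<\sigma$, so the singularity is integrable. Moreover $L=0$ unless $|z|\lc R$.

\emph{Step 2: the region $|z|\le C_1R'$.} Here $C_1$ is a large constant. Since $t=t'-z_1$, we have $L=0$ in this region unless $R\approx R'$. Then \eqref{e:L} gives $|L|\lc\kappa R^{-1-s}|z|^{s-1}$.

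Let $F_\ell=\sum_{\ell(S)=\ell}|b_S|$ and $R=2^{k+10}\ell$. We apply \eqref{e:pair}, using the first choice of $(s,\kappa)$ at distances up to $\ell$ and the second at larger distances. The region contributes to $\sum|\langle q_S,q_{S'}\rangle|$ at most a constant times
\[
\sum_\ell\Big(R^{-1-\sigma}\sum_{\ell(P)\le\ell}\ell(P)^{\sigma-1}F_\ell(P)^2
+\eps^{2c_0}R^{-1-s_0}\sum_{\ell<\ell(P)\lc R}\ell(P)^{s_0-1}F_\ell(P)^2\Big).
\]
By \eqref{e:car}, $I(|b_S|)\lc\ell(S)^{1+\sigma}\|f_S\|_1$, and $F_\ell(P)\lc|P|$ when $\ell(P)>\ell$. By \eqref{e:dy}, the last display is $\lc(2^{-k}+\eps^{2c_0})\|f\|_1$.

\emph{Step 3: the region $|z|>C_1R'$.} Now $\alpha\lc1$ forces $|z_1|\approx|z|$. So $\alpha\approx|\theta-\theta_0|/r$, where $\theta_0=z_2/z_1$ and $r=R'/|z|$. Regularity gives
\[
\int_{B(\theta_0,Cr)}\big(|\theta-\theta_0|/r\big)^{s_0-1}d\nu(\theta)\lc\nu(B(\theta_0,2Cr)),
\]
because the left side is $\lc r^\sigma$ and vanishes unless the ball meets $\supp\nu$. The same holds for translates of $\nu$, and so for $\tilde\nu$. If $\theta\in B(\theta_0,2Cr)$ and $|t+z_1|\le R'$, then $|y+te_\theta-y'|\lc R'$. Let $B_S$ be the ball of radius $C_2R_S$ concentric with $S$, with $C_2$ large. For $y'\in S'$ we obtain
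\begin{equation}\label{e:far}
|L(y,y')|\lc\eps^{2c_0}\int\frac1R\int_{|t|\lc R}R_{S'}^{-2}1_{B_{S'}}(y+te_\theta)\,dt\,d\tilde\nu(\theta).
\end{equation}

Put $w_S=\|f_S\|_1R_S^{-2}$ and $E_k=\{\sum_Sw_S1_{3B_S}>\eps^{-c_0}\}$. Then $|E_k|\lc\eps^{c_0}\|f\|_1$. Discard $S$ if
\[
\sum_{\ell(S')\ge\ell(S)}w_{S'}1_{B_{S'}}>\eps^{-c_0}\quad\text{somewhere on }B_S .
\]
In that case $T^+_{i(S)+k}b_S$ is supported in $B_S\subset E_k$, and we redefine $p_S=q_S=0$. The remaining squares satisfy $\sum w_S1_{B_S}\le\eps^{-c_0}$ everywhere, as one sees by considering the smallest ball containing a given point. By \eqref{e:far}, they contribute $\lc\eps^{c_0}\|f\|_1$ in this region. \qed

\section{Proof of Lemma \ref{l:heavy}}\label{s:heavy}

The idea is to follow a ray $y+te_\theta$ and count the rays from other points $y'$ that cross it. Large energy makes the expected count large. We show that the count is close to its expectation on most of the ray.

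\subsection{A correlation estimate}
Let $\rho_l=4^l/(N_1\cdots N_l)\approx4^{(1-\sigma)l}$ and $\nu_l=\rho_l1_{\Theta_l}$. Then $\int_J\nu_l\lc|J|^\sigma$ for every interval $J$ and every $l$. An \emph{$l$-cell} is a $4$-adic subinterval of $[0,1)$ of length $4^{-l}$.

Let $m_l(\theta,\theta')$ be the expectation of $\nu_l(\theta')$ given that $\theta\in\Theta_l$. It is $0$ if $\theta'\notin[0,1)$, and it is $\rho_l$ if $\theta,\theta'$ lie in the same $l$-cell. If they first lie in different cells at generation $k\le l$, it is $\rho_k(N_k-1)/3$. In particular
\begin{equation}\label{e:m}
m_l(\theta,\theta')\lc|\theta-\theta'|^{\sigma-1},\qquad
m_l(\theta,\theta')\ge\rho_k/3\ \text{ if $\theta,\theta'$ share a $k$-cell, $k\le l$.}
\end{equation}
Put $D_l(\theta,\theta')=\nu_l(\theta')-m_l(\theta,\theta')$.

Throughout this section $t\in[1/2,2]$. For $|z|\le2^{-9}$, the slope of $te_\theta+z$ is
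\[
\theta_z=\theta+\frac{\pi_\theta z}{t+z_1}.
\]
Let $J$ be a cell of length $\eps$. We call $z\neq0$ \emph{transversal} to $J$ if $|\pi_\theta z|\ge\eps|z|$ for all $\theta\in J$.

\begin{lemma}\label{l:cor}
Almost surely the following holds for every sufficiently short cell $J$, of length $\eps$. If $z,z'$ are transversal to $J$, $|z'|\le|z|\le\eps^4$, and $n,n'\ge0$, then
\begin{multline*}
\int_J\int D_n(\theta,\theta_z)D_{n'}(\theta,\theta_{z'})\,dt\,d\nu(\theta)\\
\le C\eps^{-2}|z|^{\sigma-1}\Big(\max(|z-z'|,4^{-n})^{\sigma-1}+|z|^c|z'|^{\sigma-1}\Big).
\end{multline*}
\end{lemma}

\begin{proof}
For all $l,l'$ and all intervals $J_1,J_2$,
\begin{multline}\label{e:two}
\int_J\int\nu_l(\theta)\big(\nu_{l'}(\theta_z)+m_{l'}(\theta,\theta_z)\big)1_{J_1}(\theta)1_{J_2}(\theta_z)\,dt\,d\theta\\
\lc\eps^{-1}|z|^{\sigma-1}\min(1,|J_1|,|J_2|)^\sigma .
\end{multline}
For the term with $\nu_{l'}$, change variables from $t$ to $\theta_z$ and use $|\partial_t\theta_z|\gtrsim\eps|z|$ and $|\theta-\theta_z|\lc|z|$. For the other term, use $m_{l'}(\theta,\theta_z)\lc(\eps|z|)^{\sigma-1}$ and $\partial_\theta\theta_z\approx1$. The same bound holds for $z'$.

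Write $l\wedge n=\min(l,n)$ and define
\[
\cC_l=\int_J\int\nu_l(\theta)D_{l\wedge n}(\theta,\theta_z)D_{l\wedge n'}(\theta,\theta_{z'})\,dt\,d\theta .
\]
By transversality, the inner integral in the lemma is continuous in $\theta$ off a finite set. So $\cC_l$ tends to the quantity we must estimate. Let $G_l$ be the same integral with each difference $\nu_\cdot-m_\cdot$ replaced by the sum $\nu_\cdot+m_\cdot$. By \eqref{e:m} and \eqref{e:two},
\begin{equation}\label{e:G}
G_l\le\cC_l+CP,\qquad P:=\eps^{-2}|z|^{\sigma-1}|z'|^{\sigma-1}.
\end{equation}
Let $\EE_{l-1}$ denote expectation given $\Theta_{l-1}$.

\emph{The drift.} Multiplying by $\nu_l(\theta)/\nu_{l-1}(\theta)$ amounts to conditioning on $\theta\in\Theta_l$. Under this conditioning, $D_l(\theta,\theta')-D_{l-1}(\theta,\theta')$ has mean zero, by the formula for $m_l$. It is $O(\nu_{l-1}(\theta'))$, and it depends only on the choice made in the $(l-1)$-cell of $\theta'$. So the two increments in $\cC_l$ are uncorrelated unless $l\le n$ and $|\theta_z-\theta_{z'}|\le4^{1-l}$. Since
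\[
\theta_{z'}-\theta_z=\frac{\pi_{\theta_z}(z'-z)}{t+z_1'},
\]
the last condition confines $\theta_z$ to an interval of length $\lc4^{-l}/|z-z'|$. By \eqref{e:two},
\[
\EE_{l-1}\cC_l-\cC_{l-1}\le a_l:=C\eps^{-1}|z|^{\sigma-1}\rho_l\min\Big(1,\frac{4^{-l}}{|z-z'|}\Big)^\sigma1_{\{l\le n\}}.
\]
As $\sigma>1/2$,
\begin{equation}\label{e:drift}
\sum_la_l\lc\eps^{-1}|z|^{\sigma-1}\max(|z-z'|,4^{-n})^{\sigma-1}.
\end{equation}

\emph{The fluctuation.} For an $(l-1)$-cell $I$, let $d_I$ be the part of the integral $G_{l-1}$ where one of $\theta,\theta_z,\theta_{z'}$ lies in $I$. Since $\nu_l\le2\nu_{l-1}$ and $m_l\le2m_{l-1}$, altering the choice made in $I$ changes $\cC_l$ by $O(d_I)$. By the bounded differences inequality \cite{McD}, the probability that $|\cC_l-\EE_{l-1}\cC_l|$ exceeds $l(\sum d_I^2)^{1/2}$ is at most $2e^{-cl^2}$. This does not use transversality.

Apply this to all cells $J$ of length at least $4^{-l}$, all values of $n\wedge l$ and $n'\wedge l$, and all $z,z'$ in a $4^{-10l}$-net. There are at most $4^{Cl}$ cases. The integrands are $O(\rho_l^3)$ and depend only on the $l$-cells of $\theta,\theta_z,\theta_{z'}$. Moving $z,z'$ to the net changes these cells on a set of $(\theta,t)$ of measure $O(4^{-9l})$. By the Borel--Cantelli lemma, almost surely, for all large $l$,
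\[
|\cC_l-\EE_{l-1}\cC_l|\le l\Big(\sum_Id_I^2\Big)^{1/2}+4^{-l}
\]
simultaneously for all such $J$ and all $z,z',n,n'$.

Now $\sum d_I\le3G_{l-1}$. For transversal $z,z'$, bound one of the two sums in $G_{l-1}$ by $2\rho_l$ and apply \eqref{e:two} to the other. This gives
\[
d_I\lc\rho_l4^{-\sigma l}P\lc4^{-(2\sigma-1)l}P .
\]
Put $\eta_l=Cl4^{-(\sigma-1/2)l}$ and $\cC_l^+=\max(\cC_l,0)$. With \eqref{e:G} we obtain
\[
\cC_l^+\le(1+\eta_l)\cC_{l-1}^++a_l+\eta_lP .
\]
Start this recursion at $l_1$, where $4^{-l_1}\approx|z|^{1/2}$. This is allowed because $|z|\le\eps^4$ and $\eps$ is small. We have $|\cC_{l_1}|\le\rho_{l_1}^2\lc|z|^{1-\sigma}P$ and $\sum_{l>l_1}\eta_l\lc|z|^c$. The lemma now follows from \eqref{e:drift}.
\end{proof}

\subsection{Proof of Lemma \ref{l:heavy}}
Fix a realization for which Lemma \ref{l:cor} holds. We may assume that $X$ is large, since otherwise $E=\emptyset$ will do. Put
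\[
\Lambda=X^{1/2},\qquad k_0=\lceil X^{1/8}\rceil,\qquad\eps=4^{-q}\approx X^{-1/20},\quad q\in\Z .
\]
Let $\tilde A$ be defined like $A$, with the interval $[1/4,4]$ in place of $[1/2,2]$, and let
\[
E=\{M\tilde Ag>X^{1/4}\}.
\]
Then $|E|\lc X^{-1/4}\|g\|_1$. The integral $\int_{E^c}Ag$ is the measure, with respect to $g(y)\,dy\,d\nu(\theta)\,dt$, of the set where $x=y+te_\theta\notin E$. Averaging $\tilde Ag$ over $B(x,C4^{-n})$ shows that, for $y\in\supp g$, $\theta\in\supp\nu$ and $n\ge0$,
\begin{equation}\label{e:max}
\begin{gathered}
\int\nu_n(\theta_{y-y'})g(y')\,dy'\lc M\tilde Ag(x),\\
h_n(y):=4^{(1-\sigma)n}\int_{B(y,4^{-n})}g\lc M\tilde Ag(x).
\end{gathered}
\end{equation}
Call $y$ \emph{diffuse} if $h_n(y)\le\Lambda$ for all $n$. By \eqref{e:max}, only diffuse points contribute.

\emph{Step 1: partners.} Define $k(y,y')=k$ by $4^{-k-1}<|y-y'|\le4^{-k}$. Since $g$ is bounded, there is $n_*>k_0$ such that the points with $k(y,y')>n_*$ contribute at most $1$ to $U^g(y)$, for every $y$. For $k\le n_*$, let $e(y,k)$ be the largest $n\in[k-1,n_*]$ with $\sum_{l=k}^nh_l(y)\le2\Lambda$.

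Call $y'$ a \emph{partner} of $y$ if $k=k(y,y')\in[k_0,n_*]$ and $e(y,k)\le e(y',k)$. Let $B$ be the set of diffuse $y$ whose partners contribute less than $\eps X$ to $U^g(y)$. Of any two points with $k(y,y')\in[k_0,n_*]$, one is a partner of the other. Hence
\[
I(g1_B)\le(2\eps X+Ck_0\Lambda+1)\|g1_B\|_1\lc\eps X\|g1_B\|_1 .
\]
By the hypotheses and the Cauchy--Schwarz inequality for $I$,
\[
X^2\|g1_B\|_1^2\le\Big(\int_BU^gg\Big)^2\le I(g1_B)I(g)\lc\eps X^2\|g1_B\|_1\|g\|_1 .
\]
So $\|g1_B\|_1\lc\eps\|g\|_1$. The points with $U^g(y)>X/\eps$ also carry mass $\lc\eps\|g\|_1$. It therefore suffices to fix a diffuse $y\notin B$ with $U^g(y)\le X/\eps$, and to show that $y+te_\theta\in E$ off a set of $(\theta,t)$ of measure $\lc X^{-c}$.

\emph{Step 2: the counting function.} Cut $[k_0,n_*]$ into consecutive blocks of integers of the form $[k,e(y,k)]$. On each block but the last, $\sum h_l(y)>\Lambda$. Since $\sum_lh_l(y)\lc U^g(y)$, there are $\lc X/(\eps\Lambda)$ blocks.

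For a partner $y'$, put $z=y-y'$ and $k(z)=k(y,y')$. Let $n(z)$ be the right endpoint of the block containing $k(z)$. Then $n(z)\le e(y,k(z))\le e(y',k(z))$, so
\begin{equation}\label{e:part}
\sum_{l=k(z)}^{n(z)}h_l(y')\le2\Lambda .
\end{equation}
Choose a measure $dw(z)\le g(y-z)\,dz$, carried by the partners, with
\[
\int|z|^{\sigma-1}\,dw(z)=V:=\eps X .
\]
For a $q$-cell $J$, let $w_J$ be the restriction of $w$ to the vectors transversal to $J$. For $\theta\in J$ put
\[
Z(\theta,t)=\int\nu_{n(z)}(\theta_z)\,dw_J(z),\qquad
\bar Z(\theta,t)=\int m_{n(z)}(\theta,\theta_z)\,dw_J(z).
\]
Applying \eqref{e:max} once for each block, we get
\begin{equation}\label{e:Z}
Z(\theta,t)\lc\frac X{\eps\Lambda}\,M\tilde Ag(y+te_\theta).
\end{equation}

\emph{Step 3: the mean.} Fix $z$ and let $k=k(z)$, so that $k>q$. The $q$-cells to which $z$ is not transversal have total $\nu$-measure $\lc\eps^\sigma$. By regularity, so does the $C4^{-k}$-neighbourhood of the endpoints of the $(k-q)$-cells. For all other $\theta$, the points $\theta$ and $\theta_z$ share a $(k-q)$-cell. Then \eqref{e:m} gives $m_{n(z)}(\theta,\theta_z)\gtrsim\eps|z|^{\sigma-1}$. By Fubini's theorem and Markov's inequality, $\bar Z\gtrsim\eps V$ for all $t$ and all $\theta$ off a set of measure $\lc\eps^\sigma$.

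\emph{Step 4: the variance.} For $z=y-y'$ as above, \eqref{e:part} gives
\[
\int_{|z'|\le|z|}\max(|z-z'|,4^{-n(z)})^{\sigma-1}\,dw(z')
\lc h_{k(z)}(y)+\sum_{l=k(z)}^{n(z)}h_l(y')\lc\Lambda .
\]
Expand $(Z-\bar Z)^2$ and use Lemma \ref{l:cor} on each of the $\eps^{-1}$ cells $J$. Since $|z|\le4^{-k_0}\le\eps^4$, we obtain
\[
\iint(Z-\bar Z)^2\,dt\,d\nu(\theta)\lc\eps^{-3}\big(V\Lambda+4^{-ck_0}V^2\big).
\]
By Chebyshev's inequality and Step 3, $Z\gtrsim\eps V$ off a set of measure
\[
\lc\eps^\sigma+\eps^{-5}\big(\Lambda/V+4^{-ck_0}\big)\lc X^{-c}.
\]
Where $Z\gtrsim\eps V$, \eqref{e:Z} gives $M\tilde Ag(y+te_\theta)\gtrsim\eps^3\Lambda\approx X^{7/20}$. Thus $y+te_\theta\in E$. This proves Lemma \ref{l:heavy}, and with it Theorem \ref{t:main}. \qed

\section{Proof of Theorem \ref{t:neg}}\label{s:neg}

Let $\nu$ be $\sigma$-regular with $0<\sigma<1/2$, and let $\Theta=\supp\nu$. In this section points of the plane are written $(t,x)$, and balls are closed. Put
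\[
\Pi_\theta f(x)=\int f(s,x+\theta s)\,ds .
\]
If $f\ge0$ is supported in $(-1,1)^2$ and $t\ge4$, then
\begin{equation}\label{e:tail}
\min(H_\nu f,M_\nu f)(t,x)\ge\frac1{2t}\int\Pi_\theta f(x-\theta t)\,d\nu(\theta).
\end{equation}
We shall find such $f$, with $\|f\|_1=1$, for which the last integral exceeds $t$ on a set of arbitrarily large measure.

For real $g$ on $\R$, let $\cE(g)=\iint g(x)g(x')|x-x'|^{\sigma-1}dx\,dx'=c\int|\hat g(\xi)|^2|\xi|^{-\sigma}d\xi$. We will control errors by
\begin{equation}\label{e:L2}
\int_0^R\!\!\int\Big|\int g_\theta(x-\theta t)\,d\nu(\theta)\Big|^2dx\,dt\lc R^{1-\sigma}\int\cE(g_\theta)\,d\nu(\theta).
\end{equation}
To see this, use Plancherel's theorem in $x$ and majorize $1_{[0,R]}(t)$ by $\psi(t/R)$, where $\hat\psi$ has compact support. For each $\xi$, apply Schur's test to the kernel $R\hat\psi(R\xi(\theta-\theta'))$. Its integral against $\nu$ is $\lc R(R|\xi|)^{-\sigma}$.

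\subsection{A Kakeya type construction}
The next lemma assigns one direction to each point of an interval so that, at time $\tau$, the overlap is proportional to $\tau$. This cancels the factor $1/t$ in \eqref{e:tail} on $\log n$ dyadic scales.

\begin{lemma}\label{l:kak}
Let $n$ be large, $q=4^{-n}$ and $\gamma=q^{n+1}$. Let $\vartheta\in\Theta$ and $0<\alpha\le1$. There are points $\theta_\omega=\vartheta+\alpha v_\omega\in\Theta$ with $|v_\omega|\le1/8$, for $\omega\in\{0,1\}^n$, a step function $\iota:[0,1]\to\{0,1\}^n$, and a set $F\subset[1/n,1]\times[1/4,3/4]$ with $|F|\approx n^{-1}\log n$, such that the following holds. For each $(\tau,\xi)\in F$, at least $n\tau/2$ words $\omega$ satisfy
\begin{equation}\label{e:word}
\iota=\omega\quad\text{on }B(\xi-v_\omega\tau,2\gamma).
\end{equation}
\end{lemma}

\begin{proof}
Let $v_\emptyset=0$. For a word $\omega$ of length $k-1$, put $v_{\omega0}=v_\omega$ and $v_{\omega1}=v_\omega+d_\omega$. By regularity we can choose $cq^k\le|d_\omega|\le q^k$ with $\vartheta+\alpha v_{\omega1}\in\Theta$. Take independent uniform phases $\varphi_\omega\in\R/\Z$. Define $\iota(x)$ letter by letter: after the prefix $\omega$, the next letter is $0$ if $x/(2d_\omega)+\varphi_\omega\in[0,1/2)$ modulo $1$, and is $1$ otherwise.

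Fix $(\tau,\xi)$ and let $a_\omega=(\xi-v_\omega\tau)/(2d_\omega)+\varphi_\omega$. These variables are independent and uniform on $\R/\Z$. Declare the empty word alive. If $\omega$ is alive, declare $\omega0$ alive when $a_\omega\in[0,1/2)$, and $\omega1$ alive when $a_\omega-\tau/2\in[1/2,1)$. This is a Galton--Watson process in which $0$, $1$, $2$ children have probabilities $\tau/2$, $1-\tau$, $\tau/2$.

Let $Z$ be the number of living words of length $n$. The usual recursions for factorial moments give $\EE Z=1$, $\EE Z^2=1+n\tau$ and $\EE Z^3\le6(n\tau)^2$ when $n\tau\ge1$. Hence $\EE(Z^21_{\{Z\ge n\tau/2\}})\ge n\tau/2$. By H\"older's inequality, $Z\ge n\tau/2$ with probability $\gtrsim1/(n\tau)$.

If $\omega'$ is the prefix of $\omega$ of length $k$, then $|v_\omega-v_{\omega'}|+2\gamma\le4q^{k+1}$. So every living word satisfies \eqref{e:word}, unless some $a_{\omega'}$ or $a_{\omega'}-\tau/2$ is within $Cq$ of $\{0,1/2\}$. That event has probability $\lc2^nq=2^{-n}$. Integrate in $(\tau,\xi)$, fix suitable phases, and shrink the resulting set $F$ if necessary.
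\end{proof}

\subsection{An increment lemma}
Lemma \ref{l:kak} uses only a small proportion of the directions at each point, so we must apply it many times. A \emph{configuration} is a finite family of pairs $(f_a,\Theta_a)$. Here $f_a\ge0$ is bounded with compact support in $(-1,1)^2$, $\sum\|f_a\|_1=1$, and $\Theta_a\subset\Theta$ is a compact set of \emph{used} directions. Put
\begin{gather*}
u(t,x)=\sum_a\int_{\Theta_a}\Pi_\theta f_a(x-\theta t)\,d\nu(\theta),\\
L=|\{(t,x):t\ge4,\ u(t,x)>t\}|,\qquad\mu=\sum_a\|f_a\|_1\,\nu(\Theta_a).
\end{gather*}

\begin{lemma}\label{l:inc}
For every $W>0$ there is $\kappa>0$ such that each configuration with $\mu\le1/2$ can be replaced by one with $L'-W\mu'\ge L-W\mu+\kappa$.
\end{lemma}

This implies Theorem \ref{t:neg}. Start with $L=\mu=0$ and iterate. After finitely many steps either $\mu>1/2$ or $L-W\mu\ge W/2$. In both cases $L\ge W/2$, and we apply \eqref{e:tail} to $f=\sum f_a$.

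\begin{proof}[Proof of Lemma \ref{l:inc}]
We choose, in this order, $n$ large, $p$ small and $D\ge10$ large, all depending only on $W$ and $\nu$. Then we choose $R$ large, and finally $\eps$ small. The last two may depend on the configuration. Let $\gamma$ be as in Lemma \ref{l:kak}.

Take compact sets $\Theta_a'\subset\Theta\setminus\Theta_a$ with $\sum\|f_a\|_1\nu(\Theta_a')\ge1/3$. Let $\{\theta_{a,j}\}_{j=1}^{J_a}$ be a maximal $D\eps$-separated subset of $\Theta_a'$. For each $a$, the balls $B_{a,j}=B(\theta_{a,j},2\eps)$ are disjoint from each other and from $\Theta_a$. By regularity,
\[
\beta:=\sum_a\|f_a\|_1J_a\eps^\sigma\approx D^{-\sigma}.
\]

\emph{Step 1: the construction.} Independently for each $a$, we build $f_{a,0}=f_a$, $f_{a,1},\dots,f_{a,J_a}$. At stage $j$, take a very large integer $N=N_{a,j}$ and put $m=\|f_a\|_1/N$. Define $\alpha$, $w$ and $\ell$ by
\begin{equation}\label{e:par}
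w=\alpha R,\qquad nm(\gamma\alpha)^\sigma=C_0wR,\qquad\ell=\frac{\gamma w}{2\eps},
\end{equation}
where $C_0$ is a large constant depending only on $\nu$. All three tend to $0$ as $N\to\infty$, and we require $\alpha\le\eps$. Let $\phi$ be the indicator, normalized in $L^1$, of the parallelogram
\[
\{(s,\theta_{a,j}s+x):0\le s\le\ell,\ 0\le x\le w\}.
\]
Sample $N$ independent points $y$ from the density $f_{a,j-1}/\|f_a\|_1$. Let $f_{a,j}$ be the sum of the $N$ \emph{atoms} $m\phi(\cdot-y)$. For large $N_{a,j}$, all supports stay inside $(-1,1)^2$.

Each point of each atom carries a set of used directions. When atoms overlap, we regard their points as distinct. A new atom first inherits the set of the point $y$ from which it was sampled; at stage $1$ this is $\Theta_a$. We then enlarge the sets as follows.

Take a maximal $4\alpha$-separated set of centres $\vartheta\in\Theta\cap B(\theta_{a,j},\eps)$. There are $\approx(\eps/\alpha)^\sigma$ of them. Apply Lemma \ref{l:kak} to each centre. Declare each pair $\Gamma=(\text{atom},\vartheta)$ \emph{active} with probability $p$, independently of everything else. If $\Gamma$ is active, add $\Theta\cap B(\theta_{\iota(x/w)},\gamma\alpha)$ to the used set of the points of the atom with cross coordinate $x$. These directions lie in $B_{a,j}$.

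The new configuration is obtained by grouping the points of the functions $f_{a,J_a}$ according to their used sets.

\emph{Step 2: the gain from one pair.} Let $u_\Gamma$ be the contribution that $\Gamma$, if active, makes to $u$ at the stage where it is created. For the atom placed at $y$, put
\[
E_\Gamma=\{y+(R\tau,\vartheta R\tau+w\xi):(\tau,\xi)\in F\}.
\]
On this set $R/(2n)\le t\le2R\tau\le2R$. Take a point of $E_\Gamma$, a word $\omega$ satisfying \eqref{e:word}, and $\theta\in B(\theta_\omega,\gamma\alpha)$. The line of slope $\theta$ through the point runs along the whole length of the atom, with $x/w$ within $2\gamma$ of $\xi-v_\omega\tau$. The integral of the atom along this line is $m/w$. If $C_0$ is large, \eqref{e:par} therefore gives
\begin{equation}\label{e:gain}
u_\Gamma\ge c\,n\tau\,\frac mw(\gamma\alpha)^\sigma\ge3t\quad\text{on }E_\Gamma .
\end{equation}
Also $|E_\Gamma|=wR|F|\approx m(\gamma\alpha)^\sigma\log n$. The sum $\Sigma=\sum_\Gamma|E_\Gamma|$ over all pairs is not random, and $\Sigma\approx\gamma^\sigma\beta\log n$.

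An active pair adds $O(m(\gamma\alpha)^\sigma)$ to $\mu$, and later sampling preserves this amount in expectation. Hence $\mu'\ge\mu$ and
\begin{equation}\label{e:cost}
\EE(\mu'-\mu)\lc p\Sigma/\log n .
\end{equation}

\emph{Step 3: the effect of sampling.} Fix $\theta$. Let $h$ be $f_{a,j-1}$, or the part of it whose used set contains $\theta$. Let $h'$ be the sum of the atoms of stage $j$ sampled from $h$. Given the past, $h'$ has mean $h*\phi$.

The $L^2$ norm of $\Pi_\theta h$ has a deterministic bound that depends only on the earlier stages. Since $\cE^{1/2}$ is a Sobolev norm of negative order, $\cE(\Pi_\theta(h*\phi-h))\to0$ uniformly as $N\to\infty$. We choose the $N_{a,j}$ so that the $\cE^{1/2}$ norms of these biases sum to at most $\eps$.

The function $\Pi_\theta\phi$ is a probability density bounded by $1/\max(w,\ell|\theta-\theta_{a,j}|)$. By \eqref{e:par}, $mw^{\sigma-1}=C_0n^{-1}\gamma^{-\sigma}R^{1+\sigma}$. Independence of the samples gives
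\begin{equation}\label{e:var}
\begin{split}
\EE\,\cE\big(\Pi_\theta(h'-h*\phi)\big)&\le Nm^2\cE(\Pi_\theta\phi)\\
&\le C_n\|f_a\|_1R^{1+\sigma}\big(1+|\theta-\theta_{a,j}|/\eps\big)^{\sigma-1}.
\end{split}
\end{equation}
These errors are martingale differences in $j$, and they are independent for different $a$. Their expected energies therefore add. We draw three consequences.

(a) For $\theta\in\Theta_a$, the distance $|\theta-\theta_{a,j}|$ is bounded below independently of $\eps$. The sum of \eqref{e:var} over $j$ is then $O(\eps^{1-2\sigma})$ for fixed $R$. This tends to $0$ because $\sigma<1/2$. By \eqref{e:L2}, the part of the new $u$ that comes from the sets $\Theta_a$ tends to the old $u$ in $L^2([0,R]\times\R)$, in probability, as $\eps\to0$.

(b) If $\theta\in B_{a,j}$, then regularity and $\sigma<1/2$ give
\[
\sum_{j'\ne j}\big(|\theta-\theta_{a,j'}|/\eps\big)^{\sigma-1}\lc\sum_{i\ge0}2^{\sigma i}(2^iD)^{\sigma-1}\lc D^{\sigma-1}.
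\]
Let $e(t,x)$ be the part of the new $u$ that comes from the newly used directions, minus $\sum_{\Gamma\text{ active}}u_\Gamma$. It is produced by the sampling at later stages. By \eqref{e:var}, \eqref{e:L2} and Chebyshev's inequality, for small $\eps$,
\begin{equation}\label{e:err}
\EE\,|\{R/(2n)\le t\le2R:|e(t,x)|\ge t\}|\le C_nD^{\sigma-1}\Sigma .
\end{equation}

(c) Let $G_\theta$ be the sum of $\Pi_\theta f_{a,j}$ over the pairs $(a,j)$ with $\theta\in B_{a,j}$. The energy of $\Pi_\theta\sum f_a$ is bounded independently of $R$ and $\eps$. So \eqref{e:var} and the sum in (b) give $\EE\int\cE(G_\theta)\,d\nu\le C_n\beta R^{1+\sigma}$ for large $R$. By \eqref{e:gain},
\[
\sum_\Gamma1_{E_\Gamma}(t,x)\lc\frac nR\int G_\theta(x-\theta t)\,d\nu(\theta).
\]
Then \eqref{e:L2} yields $\EE\sum_{\Gamma,\Gamma'}|E_\Gamma\cap E_{\Gamma'}|\le C_n\Sigma$.

\emph{Step 4: conclusion.} The sets $E_\Gamma$ do not depend on which pairs are active. By (c), for $p$ small in terms of $n$,
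\[
\EE\,\Big|\bigcup_{\Gamma\text{ active}}E_\Gamma\Big|\ge p\Sigma-C_np^2\Sigma\ge p\Sigma/2 .
\]
Let $Y$ be the measure of the part of this union where $|e|<t$. On that part the new $u$ exceeds $t$, by \eqref{e:gain}. Choose $D$ so that the right side of \eqref{e:err} is at most $p\Sigma/4$. If $\log n$ was chosen much larger than $W$, then \eqref{e:cost} gives
\[
\EE\big(Y-W(\mu'-\mu)\big)\ge p\Sigma/8 .
\]
This random variable is at most $\Sigma$. So it is at least $p\Sigma/16$ with probability at least $p/16$.

The old $u$ is bounded, so its level set lies in $\{t<R/(2n)\}$ when $R$ is large. By (a), with probability tending to $1$ as $\eps\to0$, that set loses at most $p\Sigma/32$ of its measure. Some outcome therefore satisfies
\[
L'-W\mu'\ge L-W\mu+p\Sigma/32 .
\]
Finally $p\Sigma\gtrsim p\gamma^\sigma D^{-\sigma}$, which depends only on $W$ and $\nu$.
\end{proof}

\section{Applications}\label{s:app}

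In the first three subsections, $\nu$ is a measure for which Theorem \ref{t:main} holds, and $\Omega(\cdot,\pm1)\in L\log L(\nu)$. Factors $|e_\theta|^2$ are absorbed into $\Omega$.

\subsection{Homogeneous singular integrals}
\begin{corollary}
If $\sum_\pm\int\Omega(\theta,\pm1)\,d\nu(\theta)=0$, then
\[
Tf(x)=\mathrm{p.v.}\iint\Omega(\theta,\sgn t)f(x-te_\theta)\frac{dt}{|t|}\,d\nu(\theta)
\]
is of weak type $(1,1)$. In particular, so is $H_\nu$.
\end{corollary}

\begin{proof}
For $|\xi|=1$, the multiplier is bounded by
\[
C\sum_\pm\int|\Omega(\theta,\pm1)|\big(1+\big|\log|\xi\cdot e_\theta|\big|\big)\,d\nu(\theta).
\]
This is $O(1)$ by Young's inequality, since $\int|\xi\cdot e_\theta|^{-\sigma/2}d\nu\lc1$. Apply Theorem \ref{t:main} with $K(x,y)=|x-y|^{-2}$.
\end{proof}

\subsection{Calder\'on commutators}
\begin{corollary}
Let $a$ be a real Lipschitz function on $\R^2$ and let $F\in C^\infty(\R)$. Suppose that $F$ is odd and $\Omega(\theta,-1)=\Omega(\theta,1)$, or that $F$ is even and $\Omega(\theta,-1)=-\Omega(\theta,1)$. Then the principal value operator \eqref{e:T} with
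\[
K(x,y)=\frac1{|x-y|^2}F\Big(\frac{a(x)-a(y)}{|x-y|}\Big)
\]
is of weak type $(1,1)$. The choice $F(s)=s^k$ gives the commutator of order $k$.
\end{corollary}

\begin{proof}
The kernel satisfies \eqref{e:K} with $\delta=1$. By the parity assumption, $T$ is an integrable superposition of one-dimensional operators with kernels $(s-s')^{-1}F\big((\tilde a(s)-\tilde a(s'))/(s-s')\big)$, where the functions $\tilde a$ are uniformly Lipschitz. These operators are uniformly bounded on $L^2(\R)$ by \cite{CDM}. So $T$ is bounded on $L^2(\R^2)$.
\end{proof}

\subsection{Differentiation along a null cone}
Theorem \ref{t:main}(ii) and the density of continuous functions give the following.

\begin{corollary}
For every $f\in L^1_{\rm loc}(\R^2)$ and almost every $x$,
\[
\lim_{r\to0}\frac1r\int\!\!\int_0^rf(x-te_\theta)\,dt\,d\nu(\theta)=f(x).
\]
\end{corollary}

\subsection{Integrable kernels with a Morrey bound}
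Theorem \ref{t:neg} also has a consequence for the classical operators.

\begin{corollary}
For each $\sigma\in(0,1/2)$ there is an odd $\Omega\in L^1(\mathbb S^1)$, with $\int_J|\Omega|\lc|J|^\sigma$ for all arcs $J$, such that neither $T_\Omega$ nor $M_\Omega$ is of weak type $(1,1)$.
\end{corollary}

\begin{proof}
Take a $\sigma$-regular $\nu$. By Section \ref{s:neg} there are bounded $f_k$ of integral one for which the right side of \eqref{e:tail} exceeds $1/2$ on a set of measure greater than $4^k$. That expression is continuous in $L^1_{\rm loc}$ under weak convergence of $\nu$. So the same holds for a fine mollification $\omega_k$ of $\nu$. The density $\omega=\sum2^{-k}\omega_k$ satisfies $\int_J\omega\lc|J|^\sigma$. By \eqref{e:tail} and positivity, the weak type norms of $H_{\omega\,d\theta}$ and $M_{\omega\,d\theta}$ are $\gtrsim2^k$ for every $k$. It remains to pass from slopes to angles.
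\end{proof}

Such a kernel satisfies the logarithmic conditions of Grafakos and Stefanov \cite{GS} of every order. Those conditions therefore do not imply the weak type $(1,1)$ bound.

\section{Some further problems}\label{s:prob}

\subsection{Deterministic measures} Does Theorem \ref{t:main} hold for every $\sigma$-regular measure with $\sigma>1/2$, for example the middle-thirds Cantor measure? Sections \ref{s:main} and \ref{s:light} apply to all such measures. Only Lemma \ref{l:heavy} is missing.

\subsection{The critical dimension} At $\sigma=1/2$, both Kaufman's integral in \eqref{e:L} and the sum in Step 3(b) of Lemma \ref{l:inc} diverge logarithmically. Neither of our arguments decides this case.

\subsection{Higher dimensions} Kaufman's integral suggests that the critical dimension for random measures on $\mathbb S^{d-1}$ is $(d-1)/2$. Our proof of \eqref{e:two} uses the fact that nonparallel lines in the plane meet, and it does not carry over directly.

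\end{document}
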